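\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mb}{\mathbf 1}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}

\title[An infinite self-gravitating particle system]{Global dynamics of an infinite self-gravitating particle system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinitely many particles in the plane which attract each other through the two-dimensional Newton force, softened at a fixed short distance. This interaction is neither summable at infinity nor thermodynamically stable. For almost every Poisson or shuffled lattice initial configuration, we prove that Newton's equations have a unique global tempered solution. It is the limit of the dynamics in periodic boxes, with an algebraic rate. For Poisson data we further show that large-scale density fluctuations follow the linear theory of Jeans at all times, despite the nonlinear clustering at small scales.
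\end{abstract}

\maketitle

\section{Introduction}

A homogeneous Newtonian universe is described by infinitely many equal masses obeying
\begin{equation}\label{formal}
\dot x_i=v_i,\qquad \dot v_i=\sum_{j}K(x_i-x_j),\qquad (x_i,v_i)(0)=(a_i,b_i),\qquad i=0,1,2,\dots,
\end{equation}
where the points $a_i$ fill the whole space with density one. We work in the plane with the attractive force
\begin{equation}\label{force}
K=-\nabla g,\qquad g\in C^{1,1}_{loc}(\R^2)\ \text{even},\qquad g(x)=\frac1{2\pi}\ln|x|\quad\text{for }|x|\ge\varepsilon .
\end{equation}
The softening length $\varepsilon>0$ is arbitrary and fixed. An example is $K(x)=-x/(2\pi\max\{|x|,\varepsilon\}^2)$.

The sum in \eqref{formal} does not converge absolutely. The usual remedy, which goes back to Jeans, is to screen the force at a distance $\ell$ and let $\ell\to\infty$, see \cite{Ki}. For Poisson points in the plane the variance of the screened force still grows like $\ln\ell$, so only the relative motion $X_i=x_i-x_0$ can have a limit, see \cite{GJMS}. We therefore read \eqref{formal} as
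\begin{equation}\label{newton}
\left\{\begin{array}{l}
\displaystyle \ddot X_i=\lim_{\ell\to\infty}\sum_j\bigl(K^\ell(X_i-X_j)-K^\ell(-X_j)\bigr),\qquad X_0\equiv0,\\[3mm]
X_i(0)=a_i-a_0,\qquad \dot X_i(0)=b_i-b_0,
\end{array}\right.
\end{equation}
where $K^\ell=\zeta(\cdot/\ell)K$ and $\zeta\in C_c^\infty(\R^2)$ equals one near the origin.

The theory of gravitational clustering \cite{Pe} rests on three assumptions: that this infinite system has a dynamics, that simulations in periodic boxes approximate it, and that the collapse of small structures does not disturb the linear evolution of large ones. We refer to \cite{BJGS} for numerical studies in space, to \cite{BEP} for the plane, and to \cite{GJS} for the line, where the force is explicit. To our knowledge, none of the three has been proved for \eqref{formal} in a dimension larger than one.

The construction of infinite Hamiltonian dynamics out of equilibrium began with Lanford \cite{La} in dimension one. Fritz and Dobrushin \cite{FD} treated dimension two, and Caglioti, Marchioro and Pulvirenti \cite{CMP} treated bounded potentials in dimension three. Summable tails were allowed in \cite{BPY,CMS}. In dimensions two and three these works use a superstable potential, so that a local energy controls both the velocities and the number of particles. For \eqref{force} the energy has no such property. A cluster of $n$ particles can release an energy of order $n^2$, and the particles it ejects may gather into a larger cluster.

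Other rigorous results on gravity concern a finite mass, or a finite mass per period, and a smooth limiting density. Global periodic solutions of the Vlasov--Poisson system are built in \cite{RR}. That system is derived from particles with a polynomial cut-off in \cite{LP}, and for short times without cut-off in \cite{HL}. In \eqref{newton} there is no small coupling, and the evolution is nonlinear at the scale of the interparticle distance.

We now describe the approximating systems. For an integer $L$, keep the particles with $a_j\in Q_L:=[-L/2,L/2)^2$ and repeat them, with their velocities, $L$-periodically. Let $\bar\rho=\bar\rho_L$ be the mean density of this configuration. It evolves by
\begin{equation}\label{periodic}
\dot x_i=v_i,\qquad \dot v_i=F(t,x_i),\qquad -\dv F=\Delta g*\nu,\qquad \nu:=\sum_j\delta_{x_j}-\bar\rho,
\end{equation}
where $F$ is the gradient of a periodic function. This is a finite system with a Lipschitz force, so it has a unique global solution. We put $X_i^L:=x_i-x_0$. For a periodic configuration, the indices always run over all periodic copies.

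Some notation is needed to state the result. We write $B_r(x)$ for the closed ball, $B_r:=B_r(0)$, and
\[
n_r(x):=\#\{j:\ x_j\in B_r(x)\},\qquad [f]_{x,r}:=\sum_jf\Bigl(\frac{x-x_j}{r}\Bigr)-\bar\rho\,r^2\int_{\R^2} f .
\]
For $\Lambda\ge1$, a periodic configuration with $1/2\le\bar\rho\le2$ is called \emph{$\Lambda$-regular} if all its speeds are at most $\sqrt\Lambda$ and
\begin{equation}\label{regular}
|[f]_{x,r}|\le\sqrt\Lambda\,r\,\|f\|_{C^4}\qquad\text{for all }x\in\R^2,\ r\ge\sqrt\Lambda,\ f\in C^4_c(B_1).
\end{equation}
The data $(a_i,b_i)_{i\ge0}$ are \emph{admissible} if there is $A>0$ such that, for all large $L$, their $L$-periodization is $(A\ln L)$-regular and $|\bar\rho_L-1|\le\sqrt{A\ln L}/L$. A family of $C^2$ curves $(X_i)$ is \emph{tempered} if for each $T>0$ there is $M$ such that
\begin{equation}\label{temp1}
|X_i(t)-a_i|\le M(1+|a_i|)^{1/3}
\end{equation}
and
\begin{equation}\label{temp2}
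\#\{j:\ |a_j|\le L,\ X_j(t)\in B_r(x)\}\le M\bigl(r^2+(\ln L)^{15/8}\bigr)
\end{equation}
for all $t\in[0,T]$, all $i$, and all $x\in\R^2$, $r\ge1$, $L\ge3$.

\begin{theorem}\label{main}
Let $K$ satisfy \eqref{force}, and let the data be admissible. Then \eqref{newton} has exactly one tempered solution $(X_i)$ on $[0,\infty)$, and it does not depend on $\zeta$. For each $T>0$ there is $C$ such that, for all large $L$,
\begin{equation}\label{rate}
\max_{|a_i|\le\sqrt L}\|X_i^L-X_i\|_{C^2([0,T])}\le CL^{-1/25}.
\end{equation}
The data are almost surely admissible in the following situation. The points $a_i$ form either a Poisson process of intensity one, or the lattice $\Z^2$ perturbed by i.i.d.\ displacements. The velocities $b_i$ are i.i.d., independent of the positions, and $\mathbb E\,e^{c|b_i|^2}<\infty$ for some $c>0$.
\end{theorem}

Particles at rest are allowed, and there is no smallness assumption. Theorem \ref{linear} below adds that, for Poisson data, the large-scale density fluctuation at time $t$ is $\cosh t$ times the initial one.

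The proof has three parts.
\begin{itemize}
\item We split the periodic force at a distance $R$ which is a power of $\ln L$. The far part generates a smooth flow, and we measure displacements and velocities relative to it. Each dyadic scale of the local potential energy is bounded by the sum of the squared displacements (Lemma \ref{lem_pot}).
\item There are about $\ln R$ such scales. Since the equation is of second order, the local kinetic energy grows only by a factor $e^{C\sqrt{\ln R}}$ (Lemma \ref{lem_energy}). A time average along the fastest particle shows that no speed reaches $R$ (Lemma \ref{lem_speed}).
\item It follows that a unit ball holds at most $C(\ln L)^{15/8}$ particles. Because $15/8<2$, perturbations are amplified by $L^{o(1)}$ at most. Changing the box is a polynomially small perturbation, so the periodic solutions converge (Proposition \ref{stability}).
\end{itemize}

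Several tools are borrowed. The local energy method is that of \cite{FD}, and modulating an energy by a smooth flow goes back to Brenier \cite{Br}; see \cite{Se} for repulsive particle systems. The weight $\sqrt{\ln R}$ between positions and velocities is the device of Lazarovici and Pickl \cite{LP}, which was used for averaged distances in \cite{CCS}. The time average is in the spirit of Pfaffelmoser \cite{Pf} and of \cite{CMP}, and the decomposition of the force is of the type used in \cite{FL}. The new point is that Lemma \ref{lem_pot} can replace superstability. It is a local form of Loeper's inequality \cite{Lo}, in which only one of the two densities is bounded.

We do not settle the three-dimensional problem, nor the case $\varepsilon=0$. Remark \ref{rem} locates the obstruction in three dimensions.

Section 2 decomposes the force and verifies the hypotheses for random data. In Section 3 we deduce Theorem \ref{main} from a priori bounds on the periodic system, which are proved in Section 4. Section 5 treats the large-scale fluctuations.

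\section{Preliminaries}

Fix a radial function $0\le h\in C_c^\infty(B_1)$, positive on $B_{1/2}$, with $\int h^2=1/(2\pi)$. Set
\[
H:=h*h,\qquad h_r:=r^{-1}h(\cdot/r),\qquad K_r:=\nabla(h_r*h_r)=r^{-1}(\nabla H)(\cdot/r).
\]
Then $K_r$ is odd, is supported in $B_{2r}$, and satisfies $|\nabla^kK_r|\le C_kr^{-1-k}$. The substitution $s=|x|/r$ gives
\begin{equation}\label{partial}
\int_1^\ell K_r(x)\frac{dr}r=-\frac{x}{|x|^2}\bigl(H(x/\ell)-H(x)\bigr).
\end{equation}
Since $H(0)=1/(2\pi)$, the field $K_*:=\int_1^\infty K_r\,dr/r$ is smooth and equals $-x/(2\pi|x|^2)$ outside $B_2$. Hence $K=-\nabla\varphi+K_*$, where $\varphi\in C^{1,1}$ is even and supported in $B_{r_0}$, with $r_0:=\max\{\varepsilon,2\}$.

For a configuration $(x_j)$ we write
\[
F_0(x):=-\sum_j\nabla\varphi(x-x_j),\qquad F_r(x):=\sum_jK_r(x-x_j)\quad(r\ge1).
\]
If the configuration is periodic, Poisson summation shows that $F_r$ and its derivatives decay rapidly as $r\to\infty$. Comparing Fourier coefficients, the field in \eqref{periodic} is
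\begin{equation}\label{decomp}
F=F_0+\int_1^\infty F_r\frac{dr}r,\qquad\text{with}\quad \nabla^kF_r(x)=r^{-1-k}[\nabla^{k+1}H]_{x,r}.
\end{equation}

By rescaling, \eqref{regular} holds up to a constant for test functions supported in any fixed ball. We use this without comment. Testing with a bump function shows that $\Lambda$-regular points $a_j$ satisfy
\begin{equation}\label{count0}
\#\{j:\ a_j\in B_s(x)\}\le C(s^2+\Lambda)\qquad\text{for all }x\in\R^2,\ s>0 .
\end{equation}

\begin{lemma}\label{lem_random}
The random data described in Theorem \ref{main} are almost surely admissible.
\end{lemma}

\begin{proof}
In both cases the intensity measure $\sigma$ of the points is $\Z^2$-periodic, with mass one per cell. For a bounded real function $G$ with compact support, Bernstein's inequality gives
\begin{equation}\label{bern}
\mathbb P\Bigl(\Bigl|\sum_jG(a_j)-\int G\,d\sigma\Bigr|>\sqrt{2s}\,\|G\|_{L^2(\sigma)}+s\|G\|_\infty\Bigr)\le2e^{-s}.
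\end{equation}
Let $\mu_L$ be the counting measure of the $L$-periodization. Fix $\eta\in C_c^\infty(B_3)$ equal to one on $B_2$, and set $e_k(y):=\eta(y)e^{ik\cdot y}$ for $k\in\Z^2$. We apply \eqref{bern} with $s=6(1+|k|)\ln L$ to periodized test functions restricted to $Q_L$. Outside an event of probability $CL^{-3}$, we obtain
\begin{align}
\Bigl|\int e_k\Bigl(\frac{x-y}r\Bigr)d(\mu_L-\sigma)(y)\Bigr|&\le C(1+|k|)\,r\sqrt{\ln L},\label{b1}\\
\Bigl|\int_{Q_L}e^{2\pi ik\cdot y/L}\,d(\mu_L-\sigma)(y)\Bigr|&\le C(1+|k|)\,L\sqrt{\ln L},\label{b2}
\end{align}
for all $k,x\in\Z^2$ and all integers $r\in[\sqrt{\ln L},L]$. Comparing cell by cell, we may replace $\sigma$ by Lebesgue measure in both bounds. The case $k=0$ of \eqref{b2} then reads $|\bar\rho_L-1|\le C\sqrt{\ln L}/L$.

Let $f\in C^4_c(B_1)$ and $\sqrt{\ln L}\le r\le L$. Rounding $x$ to a nearest lattice point and $r$ up to an integer replaces $f$ by some $\tilde f\in C_c^4(B_2)$ of comparable norm. A Fourier expansion on $[-\pi,\pi]^2$ gives $\tilde f=\sum c_ke_k$ with $|c_k|\le C(1+|k|)^{-4}\|f\|_{C^4}$. Thus \eqref{b1} and the bound on $\bar\rho_L$ yield $|[f]_{x,r}|\le Cr\sqrt{\ln L}\|f\|_{C^4}$. For $r\ge L$, Poisson summation and \eqref{b2} give
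\[
|[f]_{x,r}|\le C\sum_{k\ne0}\frac{r^2}{L^2}\,|\hat f(2\pi rk/L)|\,|k|\,L\sqrt{\ln L}\le CL\sqrt{\ln L}\,\|f\|_{C^4}.
\]
Finally, the probability that some particle in $Q_L$ has $|b_j|^2>A\ln L$ is at most $CL^{2-cA}$. We choose $A$ large and apply the Borel--Cantelli lemma.
\end{proof}

The next lemma controls the tidal force exerted by distant particles.

\begin{lemma}\label{lem_tidal}
Let $(a_j)$ be the positions of admissible data, or of one of their periodizations with $L$ large. Let $M>0$, and let $f\in C_c^\infty(\R^2)$ have integral zero. There are $C$ and $r_1$, independent of the period, with the following property. If $r\ge r_1$ and $|X_j-a_j|\le M(r+|a_j|)^{1/3}$ for all $j$, then
\[
\Bigl|\sum_jf\Bigl(\frac{x-X_j}r\Bigr)\Bigr|\le Cr^{4/3}\qquad\text{for }|x|\le2r .
\]
In particular, the field of the configuration $(X_j)$ satisfies $|\nabla F_r|\le Cr^{-2/3}$ on $B_{2r}$.
\end{lemma}

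\begin{proof}
Only indices with $|a_j|\le C_1r$ contribute to this sum, or to the same sum with $a_j$ in place of $X_j$. In the ball $B_{C_1r}$, the points $a_j$ coincide with a periodization of the data whose period is at most $Cr$. That periodization is $(C\ln r)$-regular. So there are at most $Cr^2$ such indices, and $|\sum_jf((x-a_j)/r)|\le Cr\sqrt{\ln r}$. Replacing $a_j$ by $X_j$ changes each term by at most $Cr^{-2/3}$. The last claim is the case $f=\nabla^2H$.
\end{proof}

For large $\ell$ we have
\[
K^\ell-\Bigl(-\nabla\varphi+\int_1^\ell K_r\frac{dr}r\Bigr)=\ell^{-1}G(\cdot/\ell),\qquad G(x):=K_*(x)+(1-\zeta(x))\frac{x}{2\pi|x|^2},
\]
and $G\in C_c^\infty$. Under \eqref{temp1}, Lemma \ref{lem_tidal} with $f=\nabla G$ shows that this difference contributes $O(|X_i|\ell^{-2/3})$ to \eqref{newton}. For tempered families, the equation in \eqref{newton} is therefore equivalent to
\begin{equation}\label{newton2}
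\ddot X_i=F_0(X_i)-F_0(0)+\int_1^\infty\bigl(F_r(X_i)-F_r(0)\bigr)\frac{dr}r,
\end{equation}
where the fields are those of the configuration $(X_j)$. This form does not involve $\zeta$. By \eqref{decomp}, each $X^L$ also solves \eqref{newton2}.

\section{Infinite volume limit: Proof of Theorem \ref{main}}

The following bounds are proved in Section 4. Their constants do not depend on the period.

\begin{proposition}\label{apriori}
For each $T\ge1$ there are $C$ and $\Lambda_0$, depending only on $T$ and $g$, with the following property. Let $\Lambda\ge\Lambda_0$, and let $(x_i,v_i)$ solve \eqref{periodic} with $\Lambda$-regular data $(a_i,b_i)$. Then, on $[0,T]$,
\begin{align}
n_r(x)&\le C(r^2+\Lambda^{15/8}),\label{A1}\\
|v_i-v_j|&\le C\Lambda^{5/4}(1+|a_i-a_j|)^{1/4},\label{A2}\\
|[f]_{x,r}|&\le C\Lambda^{5/2}r^{5/4}\|f\|_{C^4},\label{A3}
\end{align}
for all $i,j$, all $x\in\R^2$, all $r\ge1$ and all $f\in C_c^4(B_1)$.
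\end{proposition}

In the rest of this section we fix admissible data and $T\ge1$. Integrating \eqref{A2} with $\Lambda=A\ln L$ gives
\begin{equation}\label{disp}
|X_i^L(t)-a_i|\le C(\ln L)^{5/4}(1+|a_i|)^{1/4}.
\end{equation}

\begin{proposition}\label{stability}
Let $X'$ be either $X^{L'}$ with $L\le L'\le2L$, or a fixed tempered solution of \eqref{newton}. Then, for all large $L$,
\[
\max_{|a_i|\le\sqrt L}\|X_i^L-X_i'\|_{C^2([0,T])}\le L^{-1/25}.
\]
\end{proposition}

\begin{proof}
Write $X:=X^L$ and $\Gamma:=(\ln L)^{15/8}$. By \eqref{A1} and \eqref{disp}, or by temperedness, both $X$ and $X'$ satisfy
\begin{equation}\label{both}
|X_j-a_j|\le C(L+|a_j|)^{1/3},\qquad \#\{j:\ |a_j|\le L,\ X_j\in B_r(x)\}\le C(r^2+\Gamma).
\end{equation}
The particles with indices in $I:=\{i:|a_i|\le L/4\}$ belong to both systems. For these we set
\[
z_i:=X_i-X_i',\qquad s_i:=\sqrt L+|a_i|,\qquad Z(t):=\max_{i\in I}s_i^{-3/4}|z_i(t)| .
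\]
Then $z_i(0)=\dot z_i(0)=0$ and $|X_i|,|X_i'|\le s_i$. If $i\in I$ and $|a_i|>L/20$, then \eqref{both} gives
\begin{equation}\label{outer}
s_i^{-3/4}|z_i|\le CL^{-5/12}.
\end{equation}

Now let $|a_i|\le L/20$. We estimate the difference of the right-hand sides of \eqref{newton2} scale by scale. By \eqref{both}, the scales $r\le L/20$ involve only indices $j\in I$.

(i) $r\le\min\{s_i,L/20\}$. We have
\[
|K_r(X_i-X_j)-K_r(X_i'-X_j')|\le Cr^{-2}(|z_i|+|z_j|).
\]
The left-hand side is nonzero for at most $C(r^2+\Gamma)$ indices $j$, and these satisfy $s_j\le Cs_i$. The same holds with $i$ replaced by $0$. So this scale contributes at most $C(1+\Gamma r^{-2})s_i^{3/4}Z$. In the same way, $F_0$ contributes at most $C\Gamma s_i^{3/4}Z$.

(ii) $s_i\le r\le L/20$. On the set $\{|y|\le s_i\}$, the function $(y,y')\mapsto K_r(y-y')-K_r(-y')$ has gradient at most $Cr^{-2}$ in $y$ and at most $Cs_ir^{-3}$ in $y'$. At most $Cr^2$ indices $j$ contribute, and they satisfy $s_j\le Cr$. The contribution is at most
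\[
C\bigl(s_i^{3/4}+s_ir^{-1/4}\bigr)Z\le Cs_i^{3/4}Z .
\]

(iii) $r\ge L/20$. We apply Lemma \ref{lem_tidal} to each system separately. After integration in $r$, these scales contribute at most $Cs_iL^{-2/3}\le Cs_i^{3/4}L^{-5/12}$.

We integrate (i) and (ii) against $dr/r$ and use $\ln L\le\Gamma$. This gives
\begin{equation}\label{inner}
|\ddot z_i|\le Cs_i^{3/4}\bigl(\Gamma Z+L^{-5/12}\bigr).
\end{equation}
From \eqref{outer} and \eqref{inner} we deduce
\[
Z(t)\le CL^{-5/12}+C\Gamma\int_0^t(t-s)Z(s)\,ds .
\]
By Lemma \ref{gronwall}.1, $Z\le CL^{-5/12}\exp(C(\ln L)^{15/16})$. For $|a_i|\le\sqrt L$, \eqref{inner} now yields $|\ddot z_i|\le L^{3/8-5/12+o(1)}=L^{-1/24+o(1)}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The statement on random data is Lemma \ref{lem_random}.

Given $L'\ge L$, we apply Proposition \ref{stability} along the sequence $L,2L,\dots,2^nL,L'$, where $2^nL\le L'\le2^{n+1}L$. The errors form a geometric series. Hence each $X_i^L$ converges in $C^2([0,T])$, for every $T$, to a limit $X_i$, and \eqref{rate} holds.

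The limit is tempered. Indeed, \eqref{temp1} follows from \eqref{rate} and \eqref{disp} with a period of order $1+|a_i|^2$, and \eqref{temp2} follows from \eqref{rate} and \eqref{A1} with a period of order $L^2$.

The periodic solutions also satisfy \eqref{temp1}, with a constant independent of $L$. For $|a_i|\le\sqrt L$ this follows from \eqref{rate}, and for $|a_i|>\sqrt L$ from \eqref{disp}. Fix $i$. By Lemma \ref{lem_tidal}, the scales $r\ge\ell$ contribute $O(\ell^{-2/3})$ to \eqref{newton2}, both for $X$ and, uniformly in $L$, for $X^L$. The other terms involve only the finitely many particles with $|a_j|\le C\ell$, so they converge as $L\to\infty$. Letting $L\to\infty$ and then $\ell\to\infty$ shows that $X$ solves \eqref{newton2}. It therefore solves \eqref{newton} for every $\zeta$.

Finally, Proposition \ref{stability} shows that every tempered solution is the limit of $X^L$. This proves uniqueness.
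\end{proof}

\section{A priori bounds for the periodic system}

This section proves Proposition \ref{apriori}. Constants depend only on $T$ and $g$, and $\Lambda$ is large. We set
\[
R:=\Lambda^{5/4},\qquad\lambda:=\ln R,\qquad F^{\rm far}:=\int_R^\infty F_r\frac{dr}r,\qquad F^{\rm near}:=F-F^{\rm far}.
\]
The field $F^{\rm far}$ is continuous in $t$, and smooth and periodic in $x$. Let $Y_t$ be the flow it generates from rest:
\[
\ddot Y_t(a)=F^{\rm far}(t,Y_t(a)),\qquad Y_0(a)=a,\qquad\dot Y_0(a)=0 .
\]
As long as $Y_t$ is a diffeomorphism, we define
\[
U(t,\cdot):=\dot Y_t\circ Y_t^{-1},\qquad y_i:=Y_t(a_i),\qquad u_i:=x_i-y_i,\qquad w_i:=v_i-U(t,x_i).
\]
Let $[0,T_*]\subset[0,T]$ be the largest interval on which
\begin{equation}\label{boot}
\|\nabla\dot Y_t\|_\infty\le\frac1{2T}\qquad\text{and}\qquad\sup_i|w_i|\le R .
\end{equation}
Both inequalities are strict at $t=0$. We shall show that they remain strict on $[0,T_*]$. Since the left-hand sides are continuous by periodicity, this forces $T_*=T$. Until then, all times lie in $[0,T_*]$.

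By \eqref{boot}, the maps $Y_t$ and $Y_t^{-1}$ are $2$-Lipschitz and $\|\nabla U\|_\infty\le1$. In particular \eqref{count0} holds for the points $y_j$. Since $\pa_tU+U\cdot\nabla U=F^{\rm far}$, we have
\begin{equation}\label{uw}
\dot u_i=w_i+U(x_i)-U(y_i),\qquad\dot w_i=F^{\rm near}(x_i)-w_i\cdot\nabla U(x_i).
\end{equation}
It follows that
\begin{equation}\label{ubound}
|u_i(t)|\le C\int_0^t|w_i|\,ds\le CR,\qquad\text{and hence}\quad n_r(x)\le Cr^2\quad\text{for }r\ge R .
\end{equation}

For $c\in\R^2$ we use the weight
\[
\chi(t,x):=\exp\Bigl(-\sqrt{1+R^{-2}|Y_t^{-1}(x)-c|^2}\Bigr),\qquad\chi_i:=\chi(t,x_i).
\]
It satisfies $(\pa_t+U\cdot\nabla)\chi=0$ and $|\nabla\chi|\le2\chi/R$. Its values at two points within distance $CR$ are therefore comparable. In particular $\chi_i$ is comparable to $\chi(t,y_i)=\chi(0,a_i)$. Moreover,
\[
|\dot\chi_i|\le2\chi_i,\qquad\int\chi\,dx+\sum_i\chi_i\le CR^2 .
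\]
The local kinetic energy and the local displacement are
\[
E(t):=\Lambda R^2+\sup_{s\le t}\sup_c\sum_i\chi_i|w_i|^2,\qquad D(t):=\Lambda R^2+\sup_{s\le t}\sup_c\sum_i\chi_i|u_i|^2 .
\]
We also put $\delta(t):=\sqrt{D(t)}/R$, so that $\delta\ge\sqrt\Lambda$. By \eqref{ubound} and Minkowski's inequality,
\begin{equation}\label{DE}
\sqrt{D(t)}\le C\Bigl(\sqrt\Lambda\,R+\int_0^t\sqrt{E(s)}\,ds\Bigr).
\end{equation}

We first estimate the flow. A H\"older seminorm is used because the supremum norm would lose a logarithm of the period.

\begin{lemma}\label{lem_flow}
For all $a,a'\in\R^2$,
\begin{equation}\label{flow}
\|\nabla\dot Y_t\|_\infty+\|\nabla U\|_\infty\le\frac{C\delta}R,\qquad|\dot Y_t(a)-\dot Y_t(a')|\le C\delta\Bigl(\frac{|a-a'|}R\Bigr)^{1/4}.
\end{equation}
Let $f\in C_c^4(B_2)$ with $\|f\|_{C^4}\le1$, and let $[f]^y_{x,r}$ denote $[f]_{x,r}$ computed with the points $y_j$. Then
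\begin{equation}\label{fluct}
|[f]^y_{x,r}|\le C\delta r\quad\text{for }\sqrt\Lambda\le r\le2R,\qquad|[f]_{x,r}|\le C\delta r\,(r/R)^{1/4}\quad\text{for }r\ge R .
\end{equation}
\end{lemma}

\begin{proof}
Let $m(t)$ be the smallest number such that
\[
|Y_t(a)-Y_t(a')-(a-a')|\le m(t)\bigl(|a-a'|/R\bigr)^{1/4}\qquad\text{for all }a,a' .
\]
It is bounded in time, because $Y_t-\mathrm{id}$ is periodic and Lipschitz. Write $x=Y_t(a)$ and compare $f((x-y_j)/r)$ with $f((a-a_j)/r)$. Only indices with $|a_j-a|\le4r$ matter. For $r\ge\sqrt\Lambda$, \eqref{regular} and \eqref{count0} give
\[
|[f]^y_{x,r}|\le Cr\bigl(\sqrt\Lambda+m\,(r/R)^{1/4}\bigr).
\]

Let $r\ge R$. Replacing $y_j$ by $x_j$ costs at most $Cr^{-1}\sum|u_j|$, where by \eqref{ubound} the sum runs over $|a_j-a|\le Cr$. We cover this ball by $C(r/R)^2$ balls of radius $R$. On each of them, the Cauchy--Schwarz inequality gives $\sum|u_j|\le CR\sqrt D=CR^2\delta$. Hence
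\[
|[f]_{x,r}|\le Cr(\delta+m)(r/R)^{1/4}.
\]
By \eqref{decomp}, $|F_r|+r|\nabla F_r|\le C(\delta+m)(r/R)^{1/4}$. Integrating over $r\ge R$, we obtain
\[
\|\nabla F^{\rm far}\|_\infty\le\frac{C(\delta+m)}R,\qquad|F^{\rm far}(x)-F^{\rm far}(x')|\le C(\delta+m)\Bigl(\frac{|x-x'|}R\Bigr)^{1/4}.
\]
The equation for $Y$ now gives $m(t)\le C\int_0^t(\delta+m)\,ds$. Since $\delta$ is nondecreasing, $m\le C\delta$. This proves \eqref{fluct}, and \eqref{flow} follows by integrating the last display in time.
\end{proof}

The potential energy at scale $r$ is expressed through
\[
\psi_r(x):=h_r*\nu(x)=r^{-1}[h]_{x,r},\qquad\text{for which}\quad F_r=\nabla h_r*\psi_r .
\]
The next lemma bounds it by the displacement, whatever clusters have formed.

\begin{lemma}\label{lem_pot}
If $S$ is a set of indices with $x_j\in B_r(x)$ for all $j\in S$, then
\begin{equation}\label{count}
(\#S)^2\le C\sum_{j\in S}\bigl(|u_j|^2+r^2+\Lambda\bigr).
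\end{equation}
Moreover, for every center $c$,
\begin{equation}\label{pot}
\sum_i\chi_i\,n_{r_0}(x_i)\le CD,\qquad\int\chi\,\psi_r^2\,dx\le CD\quad\text{for }1\le r\le2R .
\end{equation}
\end{lemma}

\begin{proof}
List $S$ as $j_1,j_2,\dots$ by increasing $|u_j|$. The points $y_{j_1},\dots,y_{j_k}$ lie within distance $r+|u_{j_k}|$ of $x$. By \eqref{count0}, $k\le C(|u_{j_k}|^2+r^2+\Lambda)$. Summing over $k$ gives \eqref{count}.

Let $r\le\sqrt\Lambda$. We apply \eqref{count} to all particles in $B_r(x)$ and integrate against $\chi$:
\[
r^{-2}\int\chi\,n_r^2\,dx\le C\sum_j\chi_j\bigl(|u_j|^2+\Lambda\bigr)\le CD .
\]
This gives the first bound in \eqref{pot}, because $\sum_i\chi_in_{r_0}(x_i)\le C\int\chi\,n_{2r_0}^2\,dx$. It also gives the second bound for $r\le\sqrt\Lambda$, because $|\psi_r|\le C(n_r/r+\sqrt\Lambda)$.

Let $\sqrt\Lambda\le r\le2R$. We write
\[
\psi_r(x)=r^{-1}[h]^y_{x,r}+\Sigma(x),\qquad\Sigma(x):=\sum_j\bigl(h_r(x-x_j)-h_r(x-y_j)\bigr).
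\]
By \eqref{fluct}, the first term contributes at most $C\delta^2R^2=CD$. We split $\Sigma$ according to the size of $u_j$.

A term with $|u_j|\le r$ is at most $Cr^{-2}|u_j|$, and it vanishes unless $y_j\in B_{2r}(x)$. There are at most $Cr^2$ such terms.

The terms with $|u_j|>r$ add up to at most $C(\#S'+\#S'')/r$. Here $S'$ consists of those with $x_j\in B_r(x)$, and $S''$ of those with $y_j\in B_r(x)$. By \eqref{count}, $(\#S')^2\le C\sum_{S'}|u_j|^2$. By \eqref{count0}, $(\#S'')^2\le Cr^2\,\#S''\le C\sum_{S''}|u_j|^2$.

Altogether,
\[
\Sigma(x)^2\le Cr^{-2}\sum_j|u_j|^2\bigl(\mb_{|x-x_j|\le r}+\mb_{|x-y_j|\le2r}\bigr).
\]
Integrating against $\chi$ completes the proof.
\end{proof}

\begin{remark}\label{rem}
In dimension $d$, the same counting bounds only $(\#S)^{1+2/d}$ by the squared displacements, whereas the binding energy of a cluster can be of order $(\#S)^2$. This is why the argument does not extend to $d=3$.
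\end{remark}

\begin{lemma}\label{lem_energy}
On $[0,T_*]$ we have $E+D\le\Lambda^{9/8}R^2$.
\end{lemma}

\begin{proof}
Fix $c$ and consider the local modulated energy
\[
\mathcal H:=\frac12\sum_i\chi_i|w_i|^2+\frac12\sum_{i,j}\chi_i\,\varphi(x_i-x_j)-\frac12\int_1^R\!\!\int\chi\,\psi_r^2\,dx\,\frac{dr}r .
\]
All sums and integrals converge, by periodicity and the exponential decay of $\chi$. We differentiate the three terms.

$\diamond$ \emph{Kinetic term.} By \eqref{uw} and $|\dot\chi_i|\le2\chi_i$,
\[
\frac d{dt}\,\frac12\sum_i\chi_i|w_i|^2=\sum_i\chi_i\,w_i\cdot F^{\rm near}(x_i)+O(E).
\]

$\diamond$ \emph{Short-range term.} Write $v_i-v_j=w_i-w_j+U(x_i)-U(x_j)$, and exchange $i$ and $j$ in the term containing $w_j$. For $|x_i-x_j|\le r_0$ we have $|\chi_i-\chi_j||w_i|\le C\chi_i$ and $|U(x_i)-U(x_j)|\le r_0$. Since $\nabla\varphi$ is odd, \eqref{pot} gives
\[
\frac d{dt}\,\frac12\sum_{i,j}\chi_i\,\varphi(x_i-x_j)=-\sum_i\chi_i\,w_i\cdot F_0(x_i)+O(D).
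\]

$\diamond$ \emph{Field term.} Let $1\le r\le R$. We have $(\pa_t+U\cdot\nabla)\psi_r=I_1+I_2$, where
\[
I_1:=-\sum_j\nabla h_r(x-x_j)\cdot w_j,\qquad I_2:=\sum_j\nabla h_r(x-x_j)\cdot\bigl(U(x)-U(x_j)\bigr).
\]
Therefore
\[
\frac d{dt}\,\frac12\int\chi\psi_r^2\,dx=\int\chi\psi_r(I_1+I_2)\,dx+\frac12\int\chi\psi_r^2\,\dv U\,dx .
\]
The last integral is $O(D)$ by \eqref{pot}.

Since $h$ is positive on $B_{1/2}$, we have $n_r/r\le C(|\psi_{2r}|+r)$. Using $\|\nabla U\|_\infty\le\min\{1,C\delta/R\}$, we get
\[
|I_2|\le C\|\nabla U\|_\infty\,n_r/r\le C(|\psi_{2r}|+\delta).
\]
So $I_2$ also contributes $O(D)$.

In the term with $I_1$ we replace $\chi(x)$ by $\chi_j$. Since $\nabla h_r$ is odd, this produces $\sum_j\chi_jw_j\cdot F_r(x_j)$. The error is at most
\[
\frac C{rR}\int\chi|\psi_r|\sum_{x_j\in B_r(x)}|w_j|\,dx\le C\sqrt D\Bigl(\int\chi\,\frac{n_r}{r^2R^2}\sum_{x_j\in B_r(x)}|w_j|^2\,dx\Bigr)^{1/2}\le C\sqrt{DE},
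\]
where we used $n_r\le n_R\le CR^2$.

In the derivative of $\mathcal H$, the terms containing the force cancel. We are left with
\[
\frac{d\mathcal H}{dt}\le C\bigl(E+\lambda\sqrt{DE}+\lambda D\bigr)\le C\sqrt\lambda\,(E+\lambda D).
\]
By \eqref{pot}, $\mathcal H$ differs from its kinetic term by at most $C\lambda D$. At time zero the kinetic term is at most $C\Lambda R^2$, because $w_i(0)=b_i$. Taking suprema over centers and times, we find
\[
E(t)\le C\lambda D(t)+C\sqrt\lambda\int_0^t(E+\lambda D)\,ds .
\]
Together with \eqref{DE} and Lemma \ref{gronwall}.2, this gives $E+D\le C\lambda e^{C\sqrt\lambda}\Lambda R^2$. Since $\lambda=\frac54\ln\Lambda$, the factor $C\lambda e^{C\sqrt\lambda}$ is at most $\Lambda^{1/8}$ for large $\Lambda$.
\end{proof}

In particular $\delta\le\Lambda^{9/16}$. By \eqref{flow}, the first inequality in \eqref{boot} is strict. The bound $|w_i|\le C\sqrt E$ is too weak to improve the second one. We use instead that a fast particle spends little time near each slow one.

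\begin{lemma}\label{lem_speed}
On $[0,T_*]$ we have $|w_i|<R$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that $w_i(t_1)=Re$ for a unit vector $e$. Since $|w_i(0)|\le\sqrt\Lambda$, there is $t_0<t_1$ such that $e\cdot w_i(t_0)=R/2$ and $e\cdot w_i\ge R/2$ on $[t_0,t_1]$.

For $\Lambda\le r\le R$, \eqref{pot} gives
\[
|F_r(x)|\le\|\nabla h_r\|_{L^2}\|\psi_r\|_{L^2(B_r(x))}\le C\sqrt D/r .
\]
By \eqref{partial}, the remaining part of $F^{\rm near}$ comes from a kernel supported in $B_{2\Lambda}$ and bounded by $C/(1+|x|)$. Let $J$ be the set of indices $j$ such that $|x_j-x_i|\le2\Lambda$ at some time in $[t_0,t_1]$. Set
\[
\xi_j:=e\cdot(x_i-x_j),\qquad p(\xi):=\frac{\mb_{|\xi|\le2\Lambda}}{1+|\xi|}.
\]
Integrating the equation for $w_i$ in \eqref{uw} and using \eqref{flow}, we obtain
\begin{equation}\label{impulse}
\frac R2\le C\delta+\frac{C\sqrt D}\Lambda+C\sum_{j\in J}\int_{t_0}^{t_1}p(\xi_j)\,dt ,
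\end{equation}
where $\delta$, $D$ and, below, $E$ are evaluated at $t_1$.

We first count $J$. By \eqref{ubound}, each $j\in J$ satisfies $|a_j-a_i|\le CR$, and hence $|x_j-x_i|\le CR$ at all times. Thus $\sum_J|w_j|^2\le CE$ on $[0,t_1]$. By \eqref{ubound} again, at most $CE/\Lambda^2\le CR\Lambda$ indices in $J$ have $\sup_{[0,t_1]}|u_j|>\Lambda$. For the other indices, $a_j$ lies within distance $6\Lambda$ of the curve $t\mapsto Y_t^{-1}(x_i(t))$. This curve has speed at most $2|w_i|\le2R$, so its neighborhood is covered by $CR/\Lambda$ balls of radius $7\Lambda$. By \eqref{count0}, we conclude that $\#J\le CR\Lambda$.

For $j\in J$, \eqref{flow} gives $|U(x_i)-U(x_j)|\le C\delta\le R/4$. On $[t_0,t_1]$ we therefore have
\[
\dot\xi_j\ge\frac R4-|w_j|\ge\frac R8-\frac{2|w_j|^2}R .
\]
We multiply by $p(\xi_j)\in[0,1]$ and integrate in time:
\[
\int_{t_0}^{t_1}p(\xi_j)\,dt\le\frac8R\int_\R p(\xi)\,d\xi+\frac{16}{R^2}\int_{t_0}^{t_1}|w_j|^2\,dt .
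\]
The sum over $J$ is at most $C\Lambda\ln\Lambda+CE/R^2$. By Lemma \ref{lem_energy}, the right-hand side of \eqref{impulse} is then at most $C\Lambda^{9/8}$. This contradicts $R=\Lambda^{5/4}$ for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
By periodicity there are only finitely many distinct $w_i$. Hence both inequalities in \eqref{boot} are strict on $[0,T_*]$, and $T_*=T$.

For $r\ge R$, \eqref{A1} is contained in \eqref{ubound}. For $r\le R$, \eqref{count} gives $n_r^2\le CD+Cn_r(r^2+\Lambda)$. Since $\sqrt D\le\Lambda^{29/16}\le\Lambda^{15/8}$, this proves \eqref{A1}.

Next, $|v_i-\dot Y_t(a_i)|\le|w_i|+|u_i|\le CR$, so \eqref{A2} follows from \eqref{flow}. Finally, \eqref{A3} follows from \eqref{fluct} if $r\ge R$, and from $n_R\le CR^2=C\Lambda^{5/2}$ if $r\le R$.
\end{proof}

\section{Linear growth of large-scale fluctuations}

Linearizing the pressureless Euler--Poisson system at the state of rest with unit density gives $\pa_t^2\rho=\rho$ for the density fluctuation. We show that the particle system obeys this law at large scales. For $\phi\in C_c^\infty(\R^2)$ and the solution of Theorem \ref{main}, set
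\[
S_\ell(t):=\sum_i\phi\bigl(X_i(t)/\ell\bigr)-\ell^2\int_{\R^2}\phi .
\]

\begin{theorem}\label{linear}
Let the data be admissible. For each $T>0$ there is $C$ such that, for all large $\ell$,
\begin{equation}\label{jeans}
\sup_{0\le t\le T}\bigl|S_\ell(t)-S_\ell(0)\cosh t-\dot S_\ell(0)\sinh t\bigr|\le C\ell^{2/3}.
\end{equation}
For the Poisson data of Theorem \ref{main}, the process $\ell^{-1}S_\ell$ converges in law in $C([0,T])$ to $\mathcal N\cosh t$, where $\mathcal N$ is a centered Gaussian variable of variance $\int\phi^2$.
\end{theorem}

\begin{proof}
Let $L:=\lceil\ell^{25}\rceil$ and $\phi_\ell:=\phi(\cdot/\ell)$. Let $\nu:=\sum_j\delta_{X_j^L}-\bar\rho_L$, let $F$ be the field of this configuration, and put $S:=\int\phi_\ell\,d\nu$. Only $O(\ell^2)$ particles contribute to $S$ and $S_\ell$, and they have $|a_j|\le C\ell$. By \eqref{rate} and the bound on $\bar\rho_L$, we have $|S-S_\ell|\le C$ on $[0,T]$. Also $\dot S(0)=\dot S_\ell(0)$. We write $\lesssim$ for an inequality up to a constant times a power of $\ln\ell$. To prove \eqref{jeans}, it suffices to show that $|\ddot S-S|\lesssim\ell^{1/2}$.

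Differentiating twice, we get
\[
\ddot S=\sum_i\nabla^2\phi_\ell(X_i^L)\bigl(\dot X_i^L,\dot X_i^L\bigr)+\bar\rho_L\int\nabla\phi_\ell\cdot F\,dx+\int\nabla\phi_\ell\cdot\bigl(F-F(0)\bigr)\,d\nu=:J_1+J_2+J_3 .
\]

$\diamond$ \emph{The terms $J_1$ and $J_2$.} By \eqref{A2}, $|J_1|\lesssim\ell^{1/2}$. By \eqref{periodic}, $J_2=\bar\rho_L\int\Delta g*\phi_\ell\,d\nu$. The function $\Delta g$ is bounded, even, compactly supported and of integral one. Hence $|\Delta g*\phi_\ell-\phi_\ell|\le C\ell^{-2}$, and $J_2=S+O(1)$.

$\diamond$ \emph{The term $J_3$, scales $r\ge\ell$.} We split $J_3$ according to \eqref{decomp}. By \eqref{A3}, $\|\nabla^kF_r\|_\infty\lesssim r^{1/4-k}$ for all $r\ge1$ and each $k\ge0$. For $r\ge\ell$, the function $y\mapsto\nabla\phi_\ell(\ell y)\cdot(F_r(\ell y)-F_r(0))$ therefore has $C^4$ norm $\lesssim r^{-3/4}$. By \eqref{A3} again, this scale contributes $\lesssim\ell^{5/4}r^{-3/4}$.

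$\diamond$ \emph{The term $J_3$, scales $r\le\ell$.} First, $|F_r(0)\cdot\int\nabla\phi_\ell\,d\nu|\lesssim r^{1/4}\ell^{1/4}$. Next, since $K_r$ is odd,
\[
\int\nabla\phi_\ell\cdot F_r\,d\nu=\frac12\iint\Theta\,d\nu\,d\nu,\qquad\Theta(x,y):=\bigl(\nabla\phi_\ell(x)-\nabla\phi_\ell(y)\bigr)\cdot K_r(x-y).
\]
The kernel $\Theta$ is supported in $\{|x-y|\le2r,\ |x|\le C\ell\}$ and satisfies $|\nabla^k\Theta|\le C_k\ell^{-2}r^{-k}$. We cut it into $C(\ell/r)^2$ pieces by a partition of unity in $x$ at scale $r$. On each piece we apply \eqref{A3} first in $y$, to the kernel and to its derivatives in $x$, and then in $x$. The double integral is $\lesssim(\ell/r)^2\ell^{-2}r^{5/2}=r^{1/2}$.

For $F_0$, \eqref{A1} gives $|F_0(0)|\lesssim1$. The symmetrized kernel is bounded by $C\ell^{-2}$ and supported in $\{|x-y|\le r_0,\ |x|\le C\ell\}$. By \eqref{A1} and \eqref{A3}, the contribution of $F_0$ is $\lesssim\ell^{1/4}$.

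Integrating these bounds against $dr/r$ gives $|J_3|\lesssim\ell^{1/2}$. This proves \eqref{jeans}.

Now let the data be Poisson. By \eqref{regular}, replacing $a_i-a_0$ by $a_i$ changes $S_\ell(0)$ by $O(\sqrt{\ln\ell})$ almost surely. The central limit theorem for Poisson sums then shows that $\ell^{-1}S_\ell(0)$ converges in law to $\mathcal N$. Furthermore,
\[
\dot S_\ell(0)=\ell^{-1}\sum_i\nabla\phi(a_i/\ell)\cdot(b_i-b_0)+O\Bigl(|a_0|\,\ell^{-2}\sum_{|a_i|\le C\ell+|a_0|}(|b_i|+|b_0|)\Bigr).
\]
The sums $\ell^{-1}\sum_i\nabla\phi(a_i/\ell)\cdot b_i$ and $\ell^{-1}\sum_i\nabla\phi(a_i/\ell)$ are centered and have bounded variance. Hence $\dot S_\ell(0)$ is bounded in probability, and the convergence in law follows from \eqref{jeans}.
\end{proof}

\appendix

\section{Two integral inequalities}

In both statements below, the growth rate is the square root of the large parameter.

\begin{lemma}\label{gronwall}
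Let $Z$ and $E$ be bounded, nonnegative, measurable functions on $[0,T]$, and let $\alpha,\Gamma,C_0,\lambda>0$.

1. If $Z(t)\le\alpha+\Gamma\int_0^t(t-s)Z(s)\,ds$, then $Z(t)\le\alpha\cosh(\sqrt\Gamma\,t)$.

2. Let $G(t):=\bigl(\alpha+\int_0^t\sqrt{E}\,ds\bigr)^2$. If
\[
E(t)\le C_0\lambda G(t)+C_0\sqrt\lambda\int_0^t(E+\lambda G)\,ds,
\]
then $E(t)+\lambda G(t)\le(C_0+1)\lambda\alpha^2\exp\bigl((2C_0+1)\sqrt\lambda\,t\bigr)$.
\end{lemma}

\begin{proof}
1. Iterating the inequality gives $Z(t)\le\alpha\sum_{n\ge0}\Gamma^nt^{2n}/(2n)!$.

2. Put $Q:=E+\lambda G$. Then $\lambda G'=2\lambda\sqrt{GE}\le\sqrt\lambda\,Q$ almost everywhere, so $\lambda G(t)\le\lambda\alpha^2+\sqrt\lambda\int_0^tQ\,ds$. The hypothesis now yields
\[
Q(t)\le(C_0+1)\lambda\alpha^2+(2C_0+1)\sqrt\lambda\int_0^tQ\,ds,
\]
and Gronwall's lemma applies.
\end{proof}

\end{document}
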